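\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Gm}{\mathcal{G}^{\mathrm{min}}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\rd}{\mathrm{d}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\step}[1]{\medskip\noindent\textbf{#1}\par\smallskip}

\title{\textbf{The Optimal Twist Gap in the Two-Dimensional Conformal Bootstrap, and the Kink at the Ising Model}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove an optimal bound of the two-dimensional conformal bootstrap along the line of unitary minimal models. Every unitary solution of the global crossing equation for identical scalars of dimension $\Delta<1/2$ is shown to contain an operator with twist in $(\Delta,(8\Delta+2)/3]$. If no twist lies in the interior of this interval, then the solution is the four-point function of $\phi_{1,2}$ in a generalized minimal model. Virasoro symmetry is not assumed. Consequently, the largest possible gap in the nonzero twists is exactly $(8\Delta+2)/3$ for $1/8\le\Delta<1/2$, and the Ising spin correlator is the unique maximizer at $\Delta=1/8$. To the left of $1/8$, the optimal gap falls below this line at least linearly, so the optimal bound has a kink at the Ising model. For torus partition functions with $c<4$, the same argument proves the twist bound $c/6+1/3$, which had been found numerically and is attained by the level-one $SU(2)$, $SU(3)$ and $G_2$ models.
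\end{abstract}

\section{Introduction}

A magnet at its critical temperature has no preferred length scale, and its long-distance behavior is described by a conformal field theory. The conformal bootstrap constrains such theories using only positivity and the consistency of the operator product expansion; see \cite{PRV}. In numerical work, physical models keep appearing on the boundary of the allowed region. The first example was found in two dimensions by Rychkov and Vichi \cite{RV}. As a function of the external dimension $\Delta$, the bound on the lightest exchanged scalar has a kink at the Ising point $(1/8,1)$. To the right of the kink it follows the line
\begin{equation}\label{eq:line}
\Delta\longmapsto \frac{8\Delta+2}{3},
\end{equation}
which passes through the unitary minimal models. Solutions lying on this line are known \cite{LRvR,Behan}. To our knowledge, neither the line nor the kink has been derived as a bound, and Maz\'a\v{c} \cite{Mazac} singled out an analytic derivation of this shape as an important problem. Numerics alone cannot establish exact saturation. In three dimensions, a recent extrapolation suggests that the Ising model misses the corresponding bound by about $6\times10^{-6}$ \cite{GZ}.

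The wish to understand such sharp bounds also lies behind the study of total positivity of the $SL(2,\R)$ conformal block $G_h(z)$. Li \cite{Li} used total positivity to explain a one-dimensional bound, and Ouimet and Richards \cite{OR} proved that $G_h(z)$ is strictly totally positive for $h\ge1/2$ and that this threshold is sharp. Li's bound is saturated by generalized free fields, and the analytic functionals of \cite{Mazac,MP,Paulos} are adapted to spectra of the same kind. Our aim is to find the positivity property that selects the interacting models.

The quantity we study is the \emph{twist gap}, the infimum of the nonzero twists in the operator product. Operators of twist zero, that is, conserved currents, are allowed. They are present in every local two-dimensional theory, and they invalidate the lightcone bound $2\Delta$, which is proved in \cite{PQR} for spectra that have none. The best analytic bounds that we know in their presence are $2\Delta+2$ for $\Delta<1$ \cite{Mazac}, and $2\Delta+1$ for $\Delta<1/2$, which comes from a one-dimensional functional \cite[footnote~4]{Paulos}. At the Ising point they give $9/4$ and $5/4$.

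Three results are proved here. First, \eqref{eq:line} is the optimal bound on the twist gap for $1/8\le\Delta<1/2$, and the minimal-model correlator is the only solution attaining it (Theorem~\ref{thm:gap}). Thus global conformal symmetry and a condition on twists already force the null-vector differential equation of \cite{BPZ}. Second, the optimal bound has a kink at $\Delta=1/8$ (Theorem~\ref{thm:kink}). Third, a unitary torus partition function with $c<4$ has twist gap at most $c/6+1/3$, again with a unique maximizer (Theorem~\ref{thm:torus}). This last bound was found numerically by Bae, Lee and Song \cite{BLS}; the same line appears in the numerical dimension bound of \cite{CLWY}.

The original scalar problem, in which the spinning operators are unrestricted, is not settled here. Our theorem gives the scalar bound \eqref{eq:line} whenever no spinning operator has twist in $(\Delta,(8\Delta+2)/3)$. We also do not determine the optimal twist gap for $\Delta<1/8$.

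The proof begins by integrating the four-point function over one cross-ratio, with a weight chosen so that all three channels are treated alike. In the modular variable this weight is the fourth power of the Dedekind function, and the integral is analogous to a period function in the sense of Lewis and Zagier \cite{LZ}. The result is a positive measure on a half-line that solves \emph{two} one-dimensional crossing equations. The second equation is obtained by multiplying the measure by a trigonometric function whose zeros are the minimal-model weights. A dispersion relation turns this equation into an integral equation with a positive Cauchy kernel, and a maximum principle finishes the argument. The use of dispersion relations and of squared trigonometric factors follows \cite{Mazac,MP,CCH}, and treating the two cross-ratios separately follows \cite{Mazac,Paulos}. The theorems of \cite{OR} are not needed as input.

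Section~\ref{sec:def} fixes the notation, and Section~\ref{sec:tools} contains the dispersion relation and the maximum principle. Sections~\ref{sec:gap}, \ref{sec:kink} and~\ref{sec:torus} prove the three theorems. Appendices~\ref{app:growth} and~\ref{app:blocks} supply a growth estimate and the hypergeometric calculations.

\section{Definitions and notation}\label{sec:def}

The variables $z$ and $\bar z$ are independent, and complex conjugation is written $z^*$. Let $\N_0=\{0,1,2,\ldots\}$ and
\[
G_0=1,\qquad G_h(z)=z^h\,{}_2F_1(h,h;2h;z)\quad(h>0),\qquad
\mathcal S=\{(h,\bar h)\in[0,\infty)^2: h-\bar h\in2\Z\}.
\]
A \emph{solution} with external dimension $\Delta$ is a function
\[
\G(z,\bar z)=\int_{\mathcal S}G_h(z)G_{\bar h}(\bar z)\,\rd P(h,\bar h),
\]
finite on $(0,1)^2$, where $P$ is a nonnegative measure with $P(\{(0,0)\})=1$, such that
\begin{equation}\label{eq:crossing}
(z\bar z)^{-\Delta}\G(z,\bar z)=[(1-z)(1-\bar z)]^{-\Delta}\G(1-z,1-\bar z).
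\end{equation}
The spectrum need not be discrete. The \emph{twist} of $(h,\bar h)$ is $2\min(h,\bar h)$. The \emph{twist gap} is the largest $\tau$ such that the twists in $(0,\tau)$ have measure zero. Let $\tau_*(\Delta)$ be the supremum of the twist gaps of all solutions.

We use the radial coordinate of \cite{HR},
\[
\rho(z)=\frac{1-\sqrt{1-z}}{1+\sqrt{1-z}},\qquad R(z)=4\rho(z)=z\,(1+\rho(z))^2 .
\]
By \cite[Eq.~15.8.21]{DLMF},
\begin{equation}\label{eq:theta}
G_h=R^h\,{}_2F_1(\tfrac12,h;h+\tfrac12;\rho^2)=\sum_{n\ge0}\theta_n(h)R^{h+2n},
\end{equation}
where $\theta_n\ge0$, $\theta_0=1$ and $\theta_1(h)=h/[16(2h+1)]$. A \emph{radial solution} is defined like a solution, with $R^h$ in place of $G_h$; its measure is denoted by $\mu$. By \eqref{eq:theta}, every solution is a radial solution. A set of twists contained in $(0,4)$ is null for $P$ if and only if it is null for $\mu$.

From now on $0<\Delta<1/2$. Put
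\[
\delta=\frac{1-2\Delta}{6}\in(0,\tfrac16),\qquad H=1-4\delta=\frac{4\Delta+1}{3},\qquad \kappa=\sin2\pi\delta\in(0,1),
\]
\[
s(h)=\sin\pi(h+2\delta)-\kappa,\qquad g_h(z)=z^{2\delta-1}(1-z)^{-1/2-\delta}R(z)^h .
\]
The line \eqref{eq:line} is $2H$. The function $s$ has period $2$, is positive on $(0,H)$ and is negative on $(H,2)$. Its zero set in $[0,\infty)$ is $\Lambda=\{0,H\}+2\N_0$. The letter $C$ denotes positive constants that depend only on $\Delta$ and are uniform on compact subsets of $(0,1/2)$.

Finally, let
\[
u_0(z)={}_2F_1(-2\Delta,2\delta;4\delta;z),\qquad u_H(z)=z^H\,{}_2F_1(2\delta,1-2\delta;2-4\delta;z),
\]
\[
p=\frac1{2\cos2\pi\delta}\in(\tfrac12,1),\qquad r=\frac{\Gamma(H)\Gamma(1+H)}{\Gamma(1-2\delta)\Gamma(2-6\delta)}>0 .
\]
The four-point function of $\phi_{1,2}$ in the generalized minimal model is
\begin{equation}\label{eq:min}
\Gm_\Delta(z,\bar z)=[(1-z)(1-\bar z)]^{-\Delta}\Big\{u_0(z)u_0(\bar z)+\frac{1-p^2}{r^2}\,u_H(z)u_H(\bar z)\Big\}.
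\end{equation}
The unitary minimal models correspond to $\Delta=(n-2)/(2n+2)$ with $n=3,4,\ldots$, and $n=3$ is the Ising model.

\section{General tools for the crossing equation}\label{sec:tools}

Let $\HH$ be the open upper half-plane. Let $\E$ be the space of functions $E$ that are continuous on $\overline\HH\setminus\{0,1\}$, holomorphic in $\HH$, real on $(0,1)$, of order $O(|z(1-z)|^{2\delta-1})$ near $0$ and $1$, and of order $O(|z|^{-4\delta})$ at infinity. For $E\in\E$, define
\[
E^\vee(z)=E(1-z^*)^*,\qquad DE(t)=-(1-t)^{-2}\operatorname{Im}E\Big(\frac t{t-1}\Big)\quad(0<t<1).
\]
A function on $(0,1)$ is called \emph{even} if it is invariant under $z\mapsto1-z$. For $E\in\E$, this means $E^\vee=E$. Define also
\[
Kf(z)=\frac1\pi\int_0^1\frac{f(t)\,\rd t}{z+t/(1-t)},\qquad Mf(z)=Kf(z)+Kf(1-z).
\]
For $z,t\in(0,1)$, the kernel of $K$ satisfies
\begin{equation}\label{eq:K}
\frac{1-t}{\pi}\le K(z,t)=\frac{1-t}{\pi(z+t-zt)}\le\frac{1-t}{\pi\max(z,t)} .
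\end{equation}

\begin{lemma}[Dispersion relation]\label{lem:disp}
If $E\in\E$ and $z\in\HH\cup(0,1)$, then
\[
E(z)=K(DE)(z)+K(DE^\vee)(1-z).
\]
In particular, $E=MDE$ when $E$ is even. If moreover $E(z)=O(|z|^{-1-2\delta})$ at infinity, then $\int_0^1DE\,\rd t=\int_0^1DE^\vee\,\rd t$.
\end{lemma}

\begin{proof}
Schwarz reflection across $(0,1)$ and Cauchy's formula give $E(z)=\pi^{-1}\int_\R\operatorname{Im}E(x)\,(x-z)^{-1}\rd x$. Substitute $x=t/(t-1)$ on $(-\infty,0)$ and $1-x=t/(t-1)$ on $(1,\infty)$. The measure $\operatorname{Im}E(x)\,\rd x$ becomes $-DE(t)\,\rd t$ and $DE^\vee(t)\,\rd t$, respectively, which gives the formula. Under the stronger decay assumption, Cauchy's theorem gives $\int_\R E(x)\,\rd x=0$. The last assertion is the imaginary part of this identity.
\end{proof}

Write $\|f\|=\int_0^1|f(z)|\,[z(1-z)]^{-1/2}\,\rd z$.

\begin{lemma}[Maximum principle]\label{lem:max}
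For every measurable $f$,
\begin{equation}\label{eq:M}
\|Mf\|\le2\int_0^1|f(t)|\,(1-t)\,t^{-1/2}\,\rd t,
\end{equation}
and $\|Mf\|\le\|f\|$ if $f$ is even. Suppose that $U$ is real and even, $\|U\|<\infty$, and $U=\kappa MU+V$. Then $\|U\|\le\|V\|/(1-\kappa)$. If $V\ge0$, then $U\ge V$.
\end{lemma}

\begin{proof}
For $T>0$, we have $\int_0^1[z(1-z)]^{-1/2}(z+T)^{-1}\rd z=\pi[T(1+T)]^{-1/2}$. Taking $T=t/(1-t)$ gives \eqref{eq:M}. For even $f$, the right-hand side of \eqref{eq:M} equals
\[
\int_0^1|f(t)|\,\frac{(1-t)^{3/2}+t^{3/2}}{\sqrt{t(1-t)}}\,\rd t\le\|f\| .
\]
The bound on $\|U\|$ follows. If $V\ge0$, then the negative part of $U$ satisfies $U_-\le\kappa MU_-$. Hence $\|U_-\|\le\kappa\|U_-\|$, so $U\ge0$ almost everywhere and $U=\kappa MU+V\ge V$.
\end{proof}

For a real measure $\nu$ on $[0,\infty)$, write $E_\nu=\int g_h\,\rd\nu(h)$. Call $\nu$ \emph{admissible} if $\int R(z)^h\,\rd|\nu|(h)=O((1-z)^{-\Delta})$ on $(0,1)$. Since $R(16/25)=1$, an admissible measure is finite. The next two lemmas are proved in Appendices~\ref{app:growth} and~\ref{app:blocks}.

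\begin{lemma}[Radial expansions]\label{lem:radial}
Let $\nu$ and $\nu'$ be admissible, with $E_\nu(z)=E_{\nu'}(1-z)$ on $(0,1)$. Then $E_\nu\in\E$, $E_\nu(z)=O(|z|^{-1-2\delta})$ at infinity, and $(D-\kappa)E_\nu=E_{s\nu}$ on $(0,1)$.
\end{lemma}

\begin{lemma}[Minimal-model blocks]\label{lem:blocks}
For $j\in\{0,H\}$, let $f_j=[z(1-z)]^{2\delta-1}u_j=g_0\,(1-z)^{-\Delta}u_j$. Then $f_j\in\E$ and
\begin{equation}\label{eq:connection}
f_0^\vee=pf_0+\frac{1-p^2}{r}f_H,\qquad f_H^\vee=rf_0-pf_H .
\end{equation}
There are expansions $f_j=\sum_{n\ge0}a_{j,n}\,g_{j+2n}$, convergent for $0<|\rho|<1$, with $a_{j,0}=1$. Moreover, $Df_j=\kappa f_j$ and
\begin{equation}\label{eq:beta}
a_{H,1}=\theta_1(H)+\beta,\qquad \beta=\frac{(2H-1)(5H+1)(H+1)}{32(2H+1)(H+2)} .
\end{equation}
\end{lemma}

\section{The optimal twist gap}\label{sec:gap}

\begin{theorem}\label{thm:gap}
Let $0<\Delta<1/2$, and let $\G$ be a solution or a radial solution. If the twists in the open interval $\big(\Delta,(8\Delta+2)/3\big)$ have measure zero, then $\G=\Gm_\Delta$.

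Consequently, $\tau_*(\Delta)\le(8\Delta+2)/3$. For $1/8\le\Delta<1/2$ equality holds, and $\Gm_\Delta$ is the only solution whose twist gap is $\tau_*(\Delta)$.
\end{theorem}

Throughout this section, $\mu$ is the measure of a radial solution.

\subsection{Reduction to two one-dimensional equations}

Let $A(\bar h)=\int_0^1g_{\bar h}(\bar z)\,\rd\bar z$, which is finite and positive. Let $b$ be the image of $A(\bar h)\,\rd\mu(h,\bar h)$ under the projection $(h,\bar h)\mapsto h$.

\begin{lemma}[Two crossing equations]\label{lem:reduction}
The measure $b$ is admissible, and both $E_b$ and $E_{sb}$ are even.
\end{lemma}

\begin{proof}
The function $\G$ is nondecreasing in each variable. Replacing $z$ and $\bar z$ by $\max(z,\frac12)$ and $\max(\bar z,\frac12)$, and then using \eqref{eq:crossing}, gives
\begin{equation}\label{eq:apriori}
\G(z,\bar z)\le\G(\tfrac12,\tfrac12)\,[(1-z)(1-\bar z)]^{-\Delta}.
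\end{equation}
The function $g_0(\bar z)(1-\bar z)^{-\Delta}=[\bar z(1-\bar z)]^{2\delta-1}$ is integrable because $\delta>0$. Hence $b$ is admissible. Define
\[
F(z,\bar z)=\int g_h(z)g_{\bar h}(\bar z)\,\rd\mu=[z(1-z)\bar z(1-\bar z)]^{-1/2-\delta}(z\bar z)^{-\Delta}\G(z,\bar z).
\]
By \eqref{eq:crossing}, $F(z,\bar z)=F(1-z,1-\bar z)$. Therefore $E_b(z)=\int_0^1F(z,\bar z)\,\rd\bar z$ is even.

Now fix $z\in(0,1)$. By \eqref{eq:apriori}, Lemma~\ref{lem:radial} applies to $E=F(z,\cdot)$, and $E^\vee=F(1-z,\cdot)$. Hence
\[
\int_0^1(D-\kappa)E\,\rd t=\int s(\bar h)A(\bar h)\,g_h(z)\,\rd\mu=E_{sb}(z),
\]
where the last step uses $s(\bar h)=s(h)$ on $\mathcal S$. In the same way, $\int_0^1(D-\kappa)E^\vee\,\rd t=E_{sb}(1-z)$. The two integrals are equal by the last part of Lemma~\ref{lem:disp}.
\end{proof}

\subsection{The main inequality}

Let $w(h)=\int_0^1(1-t)\,g_h(t)\,\rd t>0$. The next lemma shows that the operators in the twist interval of Theorem~\ref{thm:gap} control every deviation from the minimal-model spectrum. All three integrands in it are nonnegative.

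\begin{lemma}\label{lem:main}
Every radial solution satisfies
\begin{equation}\label{eq:main}
\int_{[0,\Delta/2]}s\,\rd b+\int_{[H,\infty)}s^2w\,\rd b\le C\int_{(\Delta/2,H)}s\,\rd b .
\end{equation}
\end{lemma}

\begin{proof}
We first subtract from $E_{sb}$ the leading singularities produced by the weights below $H$. For $0\le h\le H$, write $\sigma=h+2\delta\in[2\delta,1-2\delta]$ and let
\[
e_h(z)=z^{\sigma-1}(1-z)^{\sigma-1}.
\]
These functions are even and belong to $\E$, with bounds uniform in $h$. Directly from the definition, $De_h(t)=\sin(\pi\sigma)\,t^{\sigma-1}(1-t)^{-2\sigma}$. Let $Q_h=s(h)g_h-(D-\kappa)e_h$. Since $\sin\pi\sigma=s(h)+\kappa$,
\begin{equation}\label{eq:Q}
\begin{split}
t^{1-\sigma}Q_h(t)={}&s(h)\big[(1+\rho(t))^{2h}(1-t)^{-1/2-\delta}-(1-t)^{-2\sigma}\big]\\
&+\kappa\big[(1-t)^{\sigma-1}-(1-t)^{-2\sigma}\big].
\end{split}
\end{equation}
Both brackets are $O(t)$ as $t\to0$ and $O((1-t)^{4\delta-2})$ as $t\to1$. Thus $|Q_h(t)|\le Ct^{2\delta}(1-t)^{4\delta-2}$, and \eqref{eq:K} gives
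\begin{equation}\label{eq:Qupper}
|MQ_h|\le C\quad\text{on }(0,1),\qquad 0\le h\le H .
\end{equation}
If $h\le\Delta/2$, then $2\sigma\le\frac12+\delta$ and $1-3\sigma\ge\Delta/2$. The first bracket in \eqref{eq:Q} is then nonnegative, and the second is at least $(1-t)^{3\sigma-1}-1\ge\Delta t/2$. Hence $Q_h(t)\ge\kappa\Delta t/2$, and \eqref{eq:K} gives
\begin{equation}\label{eq:Qlower}
MQ_h\ge C^{-1}\quad\text{on }(0,1),\qquad 0\le h\le\Delta/2 .
\end{equation}

Now define
\[
U=E_{sb}-\int_{[0,H)}s(h)\,e_h\,\rd b(h).
\]
By Lemmas~\ref{lem:reduction} and~\ref{lem:radial}, $U$ is an even element of $\E$. Split it as
\[
U=\int_{[0,H)}s\,(g_h-e_h)\,\rd b+\int_{[H,2]}s\,g_h\,\rd b+\int_{(2,\infty)}s\,g_h\,\rd b .
\]
As $z\to0$, the three terms are $O(z^{2\delta})$, $O(z^{-2\delta})$ and $O(z^{1+2\delta})$, and the middle one is nonpositive. Since $2\delta<1/2$ and $U$ is even, it follows that
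\begin{equation}\label{eq:limsup}
\|U\|<\infty,\qquad \limsup_{z\to0}U(z)\le0 .
\end{equation}
On the other hand, Lemmas~\ref{lem:disp} and~\ref{lem:radial} give $U=\kappa MU+V$, where
\[
V=M(D-\kappa)U=\int_{[0,H)}s\,MQ_h\,\rd b+\int_{[H,\infty)}s^2\,Mg_h\,\rd b .
\]
By \eqref{eq:K}, \eqref{eq:Qupper} and \eqref{eq:Qlower}, the function $V$ is bounded below on $(0,1)$ by the number
\[
v=C^{-1}\int_{[0,\Delta/2]}s\,\rd b+\frac2\pi\int_{[H,\infty)}s^2w\,\rd b-C\int_{(\Delta/2,H)}s\,\rd b .
\]
If $v>0$, then Lemma~\ref{lem:max} gives $U\ge v$ on $(0,1)$, which contradicts \eqref{eq:limsup}. Hence $v\le0$, and \eqref{eq:main} follows.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:gap}}

If $(h,\bar h)\in\mathcal S$ and $h<1$, then $\bar h\ge h$, so the twist is $2h$. The hypothesis therefore gives $b((\Delta/2,H))=0$. By Lemma~\ref{lem:main}, $b$ is carried by $\Lambda$. Since $A>0$ and $h-\bar h\in2\Z$, the measure $\mu$ is carried by $\Lambda^2$.

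Let $W$ be the real vector space of all $E\in\E$ such that both $E$ and $E^\vee$ are given, for $0<|\rho|<1$, by convergent series of the form $\sum_{h\in\Lambda}a_hg_h$. For such $E$, the identity \eqref{eq:phase} in Appendix~\ref{app:growth} gives $DE=\kappa E$ and $DE^\vee=\kappa E^\vee$. Suppose that the coefficient of $g_0$ vanishes in both series. Then the even function $Y=|E|+|E^\vee|$ is $O(z^{-2\delta})$ as $z\to0$, so $\|Y\|<\infty$. Lemma~\ref{lem:disp}, applied to $E$ and $E^\vee$, gives $Y\le\kappa MY$. Hence $Y=0$ by Lemma~\ref{lem:max}. This shows that $\dim W\le2$, and by Lemma~\ref{lem:blocks} the functions $f_0,f_H$ form a basis of $W$.

By Lemma~\ref{lem:radial}, the function $F$ belongs to $W$ in each variable when the other is fixed in $(0,1)$. Therefore
\[
F(z,\bar z)=\sum_{i,j\in\{0,H\}}m_{ij}\,f_i(z)f_j(\bar z).
\]
Comparing radial expansions shows that $m_{ij}=\mu(\{(i,j)\})$. Thus $m_{00}=1$, and $m_{0H}=m_{H0}=0$ because $H\notin2\Z$. By \eqref{eq:connection}, the resulting function is invariant under $(z,\bar z)\mapsto(1-z,1-\bar z)$ if and only if $m_{HH}=(1-p^2)/r^2$. Hence $\G=\Gm_\Delta$.

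Since $m_{HH}>0$, no solution has twist gap larger than $2H$. Finally, Behan \cite[Section~3.1 and Appendix~A]{Behan} proved that, for $1/8\le\Delta<1/2$, the functions $(1-z)^{-\Delta}u_0$ and $(1-z)^{-\Delta}u_H$ have nonnegative coefficients when expanded in the blocks $G_{2n}$ and $G_{H+2n}$, respectively. In this range $\Gm_\Delta$ is therefore a solution, with twist gap $2H$. \qed

\section{The kink at the Ising model}\label{sec:kink}

The number $\beta$ in \eqref{eq:beta} is the coefficient of $G_{H+2}$ in $(1-z)^{-\Delta}u_H$. It changes sign at $\Delta=1/8$, where the corresponding level-two descendant is null. The next theorem shows that this sign change bends the optimal bound.

\begin{theorem}\label{thm:kink}
For every $\Delta_0\in(0,1/8)$, there exists $\gamma>0$ such that
\[
\tau_*(\Delta)\le\frac{8\Delta+2}{3}-\gamma\Big(\frac18-\Delta\Big),\qquad \Delta_0\le\Delta\le\frac18 .
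\]
Consequently, $\tau_*(1/8)=1$, the right derivative of $\tau_*$ at $1/8$ is $8/3$, and
\[
\liminf_{\Delta\uparrow1/8}\frac{\tau_*(1/8)-\tau_*(\Delta)}{1/8-\Delta}>\frac83 .
\]
\end{theorem}

Thus the allowed region near the Ising point lies in a wedge with vertex at that point. The theorem does not exclude the possibility that the lower limit is infinite.

\subsection{Proof of Theorem~\ref{thm:kink}}

Let $\Delta\in[\Delta_0,1/8]$ and $0<\varepsilon\le1/12$, and consider a solution with twist gap at least $2(H-\varepsilon)$. We will show that $\beta\ge-C\varepsilon$ when $\varepsilon$ is small. Step~1 bounds the quadratic deviation from $\Lambda$. Step~2 deduces that $E_b$ is within $O(\varepsilon)$ of a minimal-model function. Step~3 recovers the masses near $H$ and $H+2$, and Step~4 compares them using the positivity of $P$.

The measure $b$ is carried by $\{0\}\cup[H-\varepsilon,\infty)$. Note that $H-\varepsilon>1/4>\Delta/2$ and $H-\varepsilon+2\delta>7/12$. Put
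\[
b_0=b(\{0\})>0,\qquad m=b([H-\varepsilon,H)).
\]

\step{Step 1: The quadratic deviation.}

On $[H-\varepsilon,H]$ we have $0\le s\le\pi\varepsilon$, so Lemma~\ref{lem:main} gives
\begin{equation}\label{eq:quadratic}
\int s^2w\,\rd b\le C\varepsilon m .
\end{equation}
Integrating over $[3/4,1]$ in the definition of $w$ shows that $w(h)\ge C^{-1}R(3/4)^h\ge C^{-1}$. For $t\le3/4$ and $h\ge H-\varepsilon$, we have $(R(t)/R(3/4))^h\le Ct^{H-\varepsilon}$, and hence $g_h(t)\le Ct^{-5/12}w(h)$. The nonnegative function $E_2=E_{s^2b}$ therefore satisfies
\begin{equation}\label{eq:E2}
\int_0^1(1-t)E_2(t)\,\rd t\le C\varepsilon m,\qquad E_2(t)\le C\varepsilon m\,t^{-5/12}\quad(0<t\le\tfrac34).
\end{equation}
By \eqref{eq:M}, $\|ME_2\|\le C\varepsilon m$.

\step{Step 2: Comparison with the minimal model.}

By Lemma~\ref{lem:blocks}, the function $f=f_0+(1-p)r^{-1}f_H$ is even and satisfies $Df=\kappa f$. It has the form $f=E_{b_*}$, where $b_*$ is a finite signed measure on $\Lambda$ with
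\begin{equation}\label{eq:bstar}
b_*(\{0\})=1,\qquad b_*(\{H\})=\frac{1-p}{r}>0,\qquad b_*(\{H+2\})=(\theta_1(H)+\beta)\,b_*(\{H\}).
\end{equation}
Let $E_1=E_{sb}$ and $E_0=E_b-b_0f$. Both are even elements of $\E$. Both are $O(z^{-5/12})$ as $z\to0$, so they have finite norm. For $j=0,1$, Lemmas~\ref{lem:radial} and~\ref{lem:disp} give
\[
DE_j=\kappa E_j+E_{j+1},\qquad E_j=\kappa ME_j+ME_{j+1}.
\]
Applying Lemma~\ref{lem:max} first with $j=1$ and then with $j=0$ yields $\|E_1\|+\|E_0\|\le C\varepsilon m$. By \eqref{eq:K} and \eqref{eq:E2}, the second equation then gives $|E_j|\le C\varepsilon m$ on $[\frac12,\frac34]$. Therefore,
\begin{equation}\label{eq:DE}
\int_0^1(1-t)\,|DE_j(t)|\,\rd t+\sup_{1/2\le t\le3/4}|DE_j(t)|\le C\varepsilon m,\qquad j=0,1 .
\end{equation}

\step{Step 3: The masses near $H$ and $H+2$.}

Define an arc $z_\varphi$ by $R(z_\varphi)=e^{\ii\varphi}$, $0\le\varphi\le\pi$. It avoids $\{0\}\cup[1,\infty)$. It meets the negative axis only at $z_\pi=-16/9$, and it does so transversally. Write $T=t/(1-t)$, so that $T=16/9$ corresponds to $t=16/25\in(\frac12,\frac34)$. Then $|1-z_\varphi+T|\ge C^{-1}(1+T)$ for all $t$, and
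\[
|z_\varphi+T|\ge
\begin{cases}
C^{-1}(1+T),& t\notin[\frac12,\frac34],\\
C^{-1}\big(|T-\frac{16}9|+\pi-\varphi\big),& t\in[\frac12,\frac34].
\end{cases}
\]
The formula $E_j=MDE_j$ and \eqref{eq:DE} give $|E_j(z_\varphi)|\le C\varepsilon m\log\frac{2\pi}{\pi-\varphi}$ for $\varphi<\pi$. Let $\nu=b-b_0b_*$, and note that $s\nu=sb$. Since $g_h(z_\varphi)=g_0(z_\varphi)e^{\ii h\varphi}$ and $|g_0|\ge C^{-1}$ on the arc,
\begin{equation}\label{eq:Fourier}
\int_0^\pi\Big|\int e^{\ii h\varphi}\,\rd\nu(h)\Big|\,\rd\varphi+\int_0^\pi\Big|\int e^{\ii h\varphi}s(h)\,\rd\nu(h)\Big|\,\rd\varphi\le C\varepsilon m .
\end{equation}

Let $k\in\{H,H+2\}$, and write $x=h-k$ and $\alpha=\pi(k+2\delta)$. Then $s(h)=\sin(\alpha+\pi x)-\sin\alpha$, and Taylor's formula gives
\[
\frac{s(h)}{x}=\int_0^\pi\cos(\alpha+\varphi x)\,\rd\varphi,\qquad
\frac{s(h)-s'(k)x}{x^2}=-\int_0^\pi(\pi-\varphi)\sin(\alpha+\varphi x)\,\rd\varphi .
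\]
Consequently,
\[
\frac{s(h)^2}{x^2}=s'(k)\int_0^\pi\cos(\alpha+\varphi x)\,\rd\varphi-s(h)\int_0^\pi(\pi-\varphi)\sin(\alpha+\varphi x)\,\rd\varphi .
\]
Integrate this identity against the real measure $\nu$ and apply \eqref{eq:Fourier}. On $\Lambda$, the left-hand side vanishes except at $h=k$, where it equals $S=\pi^2\cos^22\pi\delta$. Thus the quantity $I(k)=\int s(h)^2(h-k)^{-2}\,\rd b(h)$ satisfies
\begin{equation}\label{eq:I}
\big|I(k)-b_0\,S\,b_*(\{k\})\big|\le C\varepsilon m .
\end{equation}
Since $I(H)\ge C^{-1}m$, this gives $m\le Cb_0+C\varepsilon m$. Hence there exists $\varepsilon_0>0$, depending only on $\Delta_0$, such that $m\le Cb_0$ whenever $\varepsilon\le\varepsilon_0$. We assume this from now on.

\step{Step 4: Positivity of the block coefficients.}

The radial measure comes from $P$ through \eqref{eq:theta}. Therefore
\[
b=\int\sum_{n\ge0}\theta_n(h)\,\boldsymbol{\delta}_{h+2n}\,\rd\widetilde b(h)
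\]
for a nonnegative measure $\widetilde b$, where $\boldsymbol{\delta}$ denotes a point mass. In particular, $b=\widetilde b$ on $[0,2)$. Keep only the terms with $n=1$ and $h\in[H-\varepsilon,\frac32]$. Since $s$ has period $2$ and $\theta_1$ is increasing,
\[
I(H+2)\ge\theta_1(H-\varepsilon)\int_{[H-\varepsilon,3/2]}\frac{s(h)^2}{(h-H)^2}\,\rd b(h)\ge\theta_1(H-\varepsilon)\,\big(I(H)-C\varepsilon m\big).
\]
The last inequality uses \eqref{eq:quadratic} on $(\frac32,\infty)$. Insert \eqref{eq:I}, \eqref{eq:bstar} and $m\le Cb_0$, and divide by $b_0Sb_*(\{H\})$. This yields $\theta_1(H)+\beta\ge\theta_1(H-\varepsilon)-C\varepsilon$, and so $\beta\ge-C\varepsilon$.

Because $2H-1=(8\Delta-1)/3$, formula \eqref{eq:beta} now gives $1/8-\Delta\le C_1\varepsilon$, where $C_1$ depends only on $\Delta_0$. Choose $\gamma>0$ with $C_1\gamma<2$ and $\gamma\le16\min(\varepsilon_0,1/12)$. For $\Delta<1/8$, the choice $\varepsilon=\frac\gamma2(\frac18-\Delta)$ gives a contradiction. Hence $\tau_*(\Delta)\le2H-\gamma(\frac18-\Delta)$. The remaining assertions follow from Theorem~\ref{thm:gap}. \qed

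\section{The twist gap of a torus partition function}\label{sec:torus}

A \emph{partition function} of central charge $c$ is a function
\[
Z(t,\bar t)=\int e^{-2\pi t(h-c/24)}\,e^{-2\pi\bar t(\bar h-c/24)}\,\rd N(h,\bar h),
\]
finite for $t,\bar t>0$, such that $Z(t,\bar t)=Z(1/t,1/\bar t)$. Here $N$ is a nonnegative measure on $\{(h,\bar h)\in[0,\infty)^2:h-\bar h\in\Z\}$ with $N(\{(0,0)\})=1$. Let $\lambda$ be the modular lambda function, and put
\[
z=\lambda(\ii t),\qquad \bar z=\lambda(\ii\bar t),\qquad \omega(z)=\Big(\frac{z^2}{256(1-z)}\Big)^{c/24}.
\]

\begin{theorem}\label{thm:torus}
Let $0<c<4$, and let $Z$ be a partition function of central charge $c$. If the twists in $(c/16,\,c/6+1/3)$ have measure zero, then
\begin{equation}\label{eq:Z}
Z(t,\bar t)=\frac{\Gm_{c/8}(z,\bar z)}{\omega(z)\,\omega(\bar z)} .
\end{equation}
Consequently, the twist gap is at most $c/6+1/3$, and equality forces \eqref{eq:Z}.
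\end{theorem}

The function \eqref{eq:Z} is the two-character invariant of Mathur, Mukhi and Sen \cite{MMS}. The level-one $SU(2)$, $SU(3)$ and $G_2$ models have $c=1,2,14/5$ and twist gaps $1/2,2/3,4/5$, so they attain the bound. The numerical results of \cite{BLS} extend beyond $c=4$; that range is not covered by our argument, which needs $\delta>0$.

\subsection{Proof of Theorem~\ref{thm:torus}}

We use the familiar identification of $Z$ with a four-point function of twist fields; see, e.g., \cite{HMR}. Let $\Delta=c/8$ and $\G=\omega(z)\omega(\bar z)Z$. Since $\lambda(\ii/t)=1-z$, and $z^{-\Delta}\omega(z)$ is even, $\G$ satisfies \eqref{eq:crossing}. With $q=e^{-2\pi t}$, the product formula for $\lambda$ and Landen's transformation give
\[
\omega(z)\,q^{h-c/24}=q^h\prod_{n\ge1}(1-q^{2n-1})^{-c},\qquad \lambda(2\ii t)=\rho(z)^2 .
\]
It remains to expand $q$ in $\rho$. Let $x\mapsto\zeta(x)$ be the branch of $\lambda^{-1}$ that maps $\HH$ onto the ideal triangle with vertices $0,1,\ii\infty$, and let $L(x)=\ii\pi\zeta(x)-\log(x/16)$. This function extends holomorphically to $\mathbb C\setminus[1,\infty)$. It vanishes at $0$, is bounded near $1$, and is $O(\log|x|)$ at infinity. For $x>1$, we have $\operatorname{Im}L(x+\ii0)=\pi\operatorname{Re}\zeta(x)>0$. Therefore
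\[
L(x)=\frac x\pi\int_1^\infty\frac{\operatorname{Im}L(\xi+\ii0)}{\xi(\xi-x)}\,\rd\xi,
\]
so $L$ has nonnegative Taylor coefficients. Since $q=(R/16)^2e^{L(\rho^2)}$, the function $\omega(z)q^{h-c/24}$ equals $(R/16)^{2h}$ times a power series in $R^2$ with nonnegative coefficients and constant term one.

Thus $\G$ is a radial solution, in which a state $(h,\bar h)$ contributes at the points $(2h,2\bar h)+(2\N_0)^2$. The twist interval $(c/16,c/6+1/3)$ becomes $(\Delta,2H)$. Theorem~\ref{thm:gap} gives \eqref{eq:Z}, and this function contains a state of twist $H=c/6+1/3$. \qed

\appendix

\section{Proof of Lemma~\ref{lem:radial}}\label{app:growth}

We have $|\rho(z)|<1$ for $z\notin[1,\infty)$. Hence the integral defining $E_\nu$ converges locally uniformly on $\overline\HH\setminus(\{0\}\cup[1,\infty))$. It is continuous there, holomorphic in $\HH$, and real on $(0,1)$.

Let $z\in\overline\HH\setminus\{0\}$ with $\operatorname{Re}z\le\frac12$. Put $\xi=\sqrt{1-z}$, so that $|\arg\xi|\le\pi/4$ and $|\xi|\ge2^{-1/2}$. Define $x\in(0,1)$ by $\rho(x)=|\rho(z)|$. Then
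\[
\sqrt{1-x}=\frac{1-|\rho(z)|}{1+|\rho(z)|}=\frac{4\operatorname{Re}\xi}{(|1+\xi|+|1-\xi|)^2}\ge\frac{\operatorname{Re}\xi}{(1+|\xi|)^2}\ge\frac{1}{C|\xi|} .
\]
By admissibility, $E_\nu(z)=O(|g_0(z)|\,|1-z|^\Delta)$. This is $O(|z|^{2\delta-1})$ near $0$. At infinity it is $O(|z|^{-1-2\delta})$, because $\Delta=\frac12-3\delta$. The same statements hold for $\nu'$. By the identity theorem, $E_\nu(z)=E_{\nu'}(1-z^*)^*$ in $\HH$. This gives the continuous extension to $(1,\infty)$ and the required bounds for $\operatorname{Re}z\ge\frac12$.

Finally, at the point $t/(t-1)$ of the negative axis, approached from $\HH$, the coordinate $\rho$ equals $e^{\ii\pi}\rho(t)$. Substitution in the definition of $g_h$ gives
\begin{equation}\label{eq:phase}
g_h\Big(\frac t{t-1}\Big)=-e^{\ii\pi(h+2\delta)}(1-t)^2g_h(t),\qquad 0<t<1 .
\end{equation}
Taking imaginary parts and integrating against $\nu$ yields $(D-\kappa)E_\nu=E_{s\nu}$. \qed

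\section{Proof of Lemma~\ref{lem:blocks}}\label{app:blocks}

The functions $u_0$ and $u_H$ form a basis of solutions of the hypergeometric equation
\[
z(1-z)u''+4\delta(1-2z)u'+4\Delta\delta\,u=0 .
\]
Its exponents at $0$ and at $1$ are $0$ and $H$, and its solutions are $O(|z|^{2\Delta})$ at infinity. Hence $f_0,f_H\in\E$. The equation is invariant under $z\mapsto1-z$, so this map acts on the solution space as an involution. Gauss's summation formula and the reflection formula give
\[
u_0(1)=\frac{\Gamma(4\delta)\Gamma(1-4\delta)}{\Gamma(2\delta)\Gamma(1-2\delta)}=p,\qquad u_H(1)=r .
\]
These are the coefficients of $u_0(z)$ in $u_0(1-z)$ and $u_H(1-z)$. Since $r\ne0$, the involution property determines the other two coefficients, which proves \eqref{eq:connection}.

Let $y=z^2/(1-z)=R^2/(1-\rho^2)^2$. The quadratic transformation \cite[Eq.~15.8.14]{DLMF} gives
\begin{align*}
(1-z)^{-\Delta}u_0&={}_2F_1(-\Delta,\tfrac12-\delta;\tfrac12+2\delta;-y/4),\\
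(1-z)^{-\Delta}u_H&=y^{H/2}\,{}_2F_1(\delta,1-3\delta;1+\tfrac H2;-y/4),\\
G_H&=y^{H/2}\,{}_2F_1(\tfrac H2,\tfrac H2;H+\tfrac12;-y/4).
\end{align*}
For $|\rho|<1$, the argument $-y/4$ is an even holomorphic function of $\rho$ that omits $[1,\infty)$. This proves the expansions of $f_0$ and $f_H$, and \eqref{eq:phase} then gives $Df_j=\kappa f_j$. Subtracting the third line from the second, and using $\delta=(1-H)/4$, shows that the coefficient of $R^{H+2}$ in the difference is
\[
a_{H,1}-\theta_1(H)=\frac{H^2}{8(2H+1)}-\frac{(1-H)(1+3H)}{32(H+2)}=\frac{10H^3+7H^2-4H-1}{32(2H+1)(H+2)} .
\]
The numerator equals $(2H-1)(5H+1)(H+1)$, which proves \eqref{eq:beta}. \qed

\end{document}
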